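\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{nt}{Remark}
\newtheorem{Th}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\fin}{\hfill$\Box$\vspace{0.3cm}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\W}{\mathcal W}

\begin{document}
\title{Manin's conjecture over $\F_q(t)$ for moduli spaces of rank two bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count points of given height over $\F_q(t)$ on the moduli space of stable rank two bundles with fixed odd determinant on a curve over $\F_q$. The main result is the asymptotic formula conjectured by Manin and Peyre, for every finite field and every curve of genus at least two. In genus two and odd characteristic these varieties are smooth intersections of two quadrics in $\PP^5$.
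\end{abstract}

\section{Introduction}

Around 1990 Yu.~I.~Manin and his coauthors conjectured an asymptotic formula for the number of rational points of bounded height on a Fano variety \cite{FMT,BM}. The leading constant was predicted by E.~Peyre \cite{Pe1,Pe2}. For a variety $N$ over $\F_q$, the points over $K=\F_q(t)$ are the morphisms $f\colon\PP^1\to N$. The anticanonical height of $f$ is $q^{\deg f^*\omega_N^{-1}}$, so the conjecture counts rational curves of large degree.

Most of the known cases use a large group acting on $N$, as for flag varieties \cite{Pe2} and toric varieties \cite{Bo}, or equations in many variables, as in the circle method \cite{BV}. For two quadratic equations over $\F_q(t)$, P.~Vishe brought the circle method down to nine variables \cite{Vi}. A topological method of R.~Das, B.~Lehmann, S.~Tanimoto and P.~Tosteson gives a version of the conjecture for split quartic del Pezzo surfaces when $q$ is large \cite{DLTT}.

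Let $C$ be a curve of genus $g\ge2$ over $\F_q$ and $\Lambda$ a line bundle of odd degree on $C$. From now on $N$ is the moduli space of stable rank two bundles on $C$ with determinant $\Lambda$. This is a smooth Fano variety of dimension $3g-3$, Picard number one and index two (see \cite{Ra}), and it has no positive-dimensional group of automorphisms. For $g=2$ and $q$ odd it is a smooth intersection of two quadrics in six variables \cite{Ne,DR}.

{\bf Problem.} {\em Prove the conjecture of Manin and Peyre for $N$ over $\F_q(t)$.}

The closest earlier work is geometric. A.-M.~Castravet determined the components of the spaces of rational curves on $N$ over the complex numbers \cite{Ca}. As far as we know, the asymptotic formula has not been proved for any curve $C$.

We solve the problem for all $C$ and all $q$. There is an explicit proper closed subset $Y\subset N$ such that, for every non-empty open $U\subset N_K$ disjoint from $Y_K$,
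\begin{equation}\label{main}
\sharp\{f\in U(K):\ \deg f^*\omega_N^{-1}=2e\}\sim c\,q^{2e}\qquad(e\to\infty),
\end{equation}
where
\begin{equation}\label{const}
c=\frac{q^{3g-3}}{1-q^{-1}}\prod_{v}\Bigl(1-\frac1{q_v}\Bigr)\frac{\sharp N(\F_{q_v})}{q_v^{3g-3}}>0 .
\end{equation}
Here $v$ runs through the closed points of $\PP^1$ and $q_v=q^{\deg v}$. This is Peyre's constant. The full statement, which includes equidistribution of the values $f(v)$, is theorem~\ref{t2}.

A morphism $\PP^1\to N$ is a bundle on the surface $C\times\PP^1$ which is stable on every curve $C\times v$. We first drop the stability condition and describe the bundles by means of the other projection, as collections of local data at the points of $C$. The adelic group $\SL(\A)$ of the curve $C$ acts on these collections, although no corresponding group acts on $N$. We show that for most orbits the restrictions to finitely many curves $C\times v$ are nearly independent (theorem~\ref{t1}). A sieve then restores the stability condition.

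Section~\ref{s3} contains estimates for bundles on a curve. Section~\ref{s4} treats limits of invariant measures, section~\ref{s5} applies this to bundles on the surface, and section~\ref{s6} carries out the sieve.

Several of the techniques are borrowed. The count of bundles on a ruled surface by elementary transformations is due to K.~Yoshioka \cite{Yo}. Section~\ref{s4} follows M.~Ratner's argument for semisimple groups \cite{Rt} in the form given by M.~Einsiedler \cite{Ei}, together with ideas from \cite{MS,EMV}. A measure classification under restrictions on the characteristic is in \cite{EG}. We prove the special case that we need in full, since we allow every characteristic. Lemma~\ref{tight} uses the recurrence method of A.~Eskin and G.~Margulis \cite{EM}. For homogeneous varieties, adelic equidistribution was applied to Manin's conjecture in \cite{GO}.

\section{Notations}

We put $k=\F_q$. The curve $C$ is smooth, projective and geometrically connected over $k$. We put $d=\deg\Lambda$, $h=\sharp\Pic^0(C)$ and $F=k(C)$. The adele ring of $F$ is $\A$, and the zeta function of $C$ is $\zeta_C(s)=Z_C(q^{-s})$.

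Let $S=C\times\PP^1$ and let $\pi\colon S\to C$ be the projection. Closed points of $C$ are denoted by $x,y$, and closed points of $\PP^1$ by $v$. Their residue fields $k_x,k_v$ have $q_x,q_v$ elements. The completion of $F$ at $x$ is $F_x$, with ring of integers $\cO_x$. We put $C_v=C\times v$. The restrictions of a sheaf $E$ on $S$ to $C_v$ and to $C_K$ are $E_v$ and $E_K$.

A {\em bundle} is a locally free sheaf of rank two. Degrees on a curve are taken over its own field of constants, unless stated otherwise. For a line subsheaf $A$ of a bundle $V$ on a curve we put
$$\nu(A)=2\deg A-\deg V,\qquad \nu(V)=\max_A\nu(A).$$
A line {\em subbundle} is a saturated line subsheaf. There is at most one line subbundle with $\nu(A)>0$. If $\deg V$ is odd, then $V$ is geometrically stable exactly when $\nu(V)<0$.

The {\em mass} of a set of isomorphism classes of bundles, on a projective variety with field of constants $\F_Q$, is $\sum (Q-1)/\sharp\Aut V$. Implied constants depend only on $C$, unless stated otherwise.

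\section{Bundles on a curve}\label{s3}

In this section $v$ is fixed, $Q=q_v$, and $h_v=\sharp\Pic^0(C_v)=Q^g(1+O(Q^{-1/2}))$.

\subsection{Masses and mean values}

We use two classical formulas for $\SL$ over a function field \cite{We,HN}. The first says that the bundles on $C_v$ with any given determinant have total mass
\begin{equation}\label{mass}
Q^{3g-3}\zeta_{C_v}(2).
\end{equation}
Let $\Bun_v$ be the set of bundles on $C_v$ with determinant $\Lambda$, and let $P_v$ be the probability measure on it which is proportional to the mass. The second is Siegel's mean value formula: for a line bundle $A$ on $C_v$,
\begin{equation}\label{siegel}
\int(\sharp\Hom(A,V)-1)\,dP_v(V)=Q^{\,d-2\deg A+2-2g}.
\end{equation}

\begin{prop}\label{p1}
For odd $n\ge1$ we have
\begin{equation}\label{hn}
P_v(\nu=n)=\frac{h_vQ^{g-1-n}}{(Q-1)Q^{3g-3}\zeta_{C_v}(2)}=Q^{1-g-n}\bigl(1+O(Q^{-1/2})\bigr).
\end{equation}
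The probability of stability
$$p_v=\frac{\sharp N(k_v)}{Q^{3g-3}\zeta_{C_v}(2)}$$
is positive, and $p_v=1-O(Q^{-g})$.
\end{prop}
\proof A bundle with $\nu=n$ is canonically an extension of $A'=\Lambda A^{-1}$ by a line bundle $A$ of degree $(d+n)/2$. For each of the $h_v$ choices of $A$ the mass is
$$\frac{\sharp\Ext^1(A',A)}{(Q-1)\,\sharp\Hom(A',A)}=\frac{Q^{g-1-n}}{Q-1}.$$
This gives~(\ref{hn}). Let $\theta_1,\dots,\theta_{2g}$ be the Frobenius eigenvalues of $C_v$. Summation over $n$ gives
$$1-p_v=\prod_{i=1}^{2g}Q^{-1/2}\,\frac{1-\theta_i/Q}{1-\theta_i/Q^2}.$$
Since $|\theta_i|=Q^{1/2}$, we have $|1-\theta_i/Q^2|^2-Q^{-1}|1-\theta_i/Q|^2=(1-Q^{-1})(1-Q^{-2})>0$. So every factor has absolute value less than $1$.
\fin

\subsection{Line subbundles}

For $V\in\Bun_v$ and odd $n$, let $s_n(V)$ be the number of line subbundles $A\subset V$ with $\nu(A)=-n$. We assume in this subsection that $Q>4g^2$, so that $C_v$ has a rational point.

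\begin{lemma}\label{sub}
The following estimates hold.
\begin{enumerate}
\item $s_n(V)\le2Q^{n+1}$ for all $n\ge1$.
\item If $V$ is stable, then $s_1(V)\le2g$.
\item If $V$ is unstable and $s_1(V)>0$, then $\nu(V)=1$ and $s_1(V)\le Q$.
\end{enumerate}
\end{lemma}
\proof 1. For two distinct such subbundles, the map $A_1\to V/A_2$ is non-zero and has $n$ zeros. So a subbundle is determined by its restriction to $(n+1)x$, where $x$ is a rational point. There are $(Q+1)Q^n$ possible restrictions.

2. Fix a subbundle $A$ with $\nu(A)=-1$. Put $A'=V/A$ and $M=A'A^{-1}$, so $\deg M=1$. The extension class is a non-zero functional $\xi$ on the $g$-dimensional space $H^0(\omega M)$. Any other such subbundle is a lifting of $A'(-x)$ to $V$, for some rational point $x$. The existence of a lifting means that $H^0(\omega M(-x))\subset\ker\xi$, and then these spaces coincide. By the Riemann--Roch theorem $H^0(M^{-1}(x))=0$, so the lifting is unique. A fixed non-zero element of $\ker\xi$ vanishes at every such $x$, and it has $2g-1$ zeros.

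3. Let $A_0$ be the destabilizing subbundle. A subbundle with $\nu=-1$ has a non-zero map to $V/A_0$. Comparing degrees, we see that $\nu(A_0)=1$ and that this map is an isomorphism. The splittings of $V\to V/A_0$ form a torsor under the sections of a line bundle of degree one, and there are at most $Q$ such sections.
\fin

\begin{lemma}\label{many}
If $n=8g+1$ and $\nu(V)\le2g+1$, then $s_n(V)=Q^{n+1-g}(1+O(Q^{-1/2}))$.
\end{lemma}
\proof Let $r_j$ be the number of all line subsheaves with $\nu=-j$. If $j\ge6g-1$ and $\deg A=(d-j)/2$, then $\Hom(V,A\omega)=0$, that is, $H^1(V\otimes A^{-1})=0$. Hence
$$s_j\le r_j=h_v\frac{Q^{j+2-2g}-1}{Q-1}=Q^{j+1-g}(1+O(Q^{-1/2})).$$
Passing to saturations, we get $r_n-s_n\ll\sum_{j<n}Q^{(n-j)/2}s_j$. The terms with $j\ge6g-1$ are $O(Q^{n-g})$. The terms with $1\le j\le6g-3$ are $O(Q^{7g})$ by lemma~\ref{sub}. There is at most one subbundle with $j<0$, and it contributes $O(Q^{5g+1})$. Since $n-g=7g+1$, the lemma follows.
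\fin

\section{Invariant measures}\label{s4}

\subsection{Subgroups containing the diagonal}

We fix a place $y$ with uniformizer $\varpi$, and a finite set $I$. Let $G=\SL(F_y)^I$ and let $H\subset G$ be the diagonal copy of $\SL(F_y)$. Put $G_0=\SL(\cO_y)^I$, and let $G_j$ be its principal congruence subgroup of level $\varpi^j$.

A partition of $I$ defines the subgroup $L\subset G$ of elements which are constant on each block. We call it a {\em partition subgroup}. Choose one index in each block, and let $D$ be the normal subgroup of elements which are trivial at the chosen indices. Put $L_j=L\cap G_j$ and $D_j=D\cap G_j$. Then $G=L\ltimes D$ and $G_j=L_jD_j$.

\begin{lemma}\label{group}
If a subgroup $\Sigma\subset G$ contains $H$, then there is a partition subgroup $L\subset\Sigma$ such that $\Sigma\cap D_1=\{1\}$.
\end{lemma}
\proof Let $Z$ be the centre of $G$. The group $G/Z$ is a power of the simple group $\mathrm{PSL}_2(F_y)$. Call two indices equivalent if the corresponding coordinates agree on $\Sigma Z/Z$, and let $L$ be the resulting partition subgroup.

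The diagonal is a maximal subgroup in the square of a simple group. So $\Sigma Z/Z$ surjects onto the product of any two inequivalent factors. A subgroup of a finite product of perfect groups which surjects onto each pair of factors is the whole product, as one sees by taking iterated commutators. Thus $\Sigma Z=LZ$, and $L=[L,L]=[\Sigma,\Sigma]\subset\Sigma$. Finally, $D\cap LZ\subset Z$ and $Z\cap G_1=\{1\}$.
\fin

Let $u(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)\in H$. We denote the group of these elements by $U^+$ and its transpose by $U^-$. Put $B_n=\varpi^{-n}\cO_y$. Proportions and averages on compact groups refer to Haar measure.

\begin{lemma}\label{poly}
Let $j\ge M\ge1$, and suppose that $r\in D_j$ does not commute with $U^+$. Put $r(s)=u(-s)ru(s)$. There is $n\ge\lfloor(j-M)/2\rfloor$ with the following properties.
\begin{enumerate}
\item $r(s)\in D_M$ for all $s\in B_n$.
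\item For $M'>M$, the proportion of $s\in B_n$ with $r(s)\in D_{M'}$ is at most $2q_y^{-(M'-M-1)/2}$.
\item If $l\le n$, $s\in B_n$ and $s'\in B_l$, then $r(s+s')\equiv r(s)\pmod{\varpi^{n-l}}$.
\end{enumerate}
The same holds for $U^-$.
\end{lemma}
\proof The entries of $r(s)-1$ are polynomials of degree at most two with coefficients in $\varpi^j\cO_y$, and not all of them are constant. Take the largest $n$ for which all coefficients of $r(\varpi^{-n}s)-1$ lie in $\varpi^M\cO_y$. The lower bound for $n$ and statements 1 and 3 follow.

By maximality, some coefficient has valuation at most $M+1$. If a polynomial of degree at most two over $\cO_y$ has a unit coefficient, then it is divisible by $\varpi^l$ on a subset of $\cO_y$ of measure at most $2q_y^{-l/2}$. This is seen by writing it as a product of primitive linear factors over an algebraic closure. Statement 2 follows.
\fin

\subsection{Limits of measures}

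Let $\Gamma\subset G$ be a discrete subgroup and $X=\Gamma\backslash G$. For $w\in H$, let $\|w\|$ be the largest absolute value of an entry of $w$.

\begin{prop}\label{rigid}
Let $\mu_i$ be $H$-invariant probability measures on $X$ which converge weakly to a probability measure $\mu$. Suppose that the following conditions hold.
\begin{itemize}
\item[(a)] For each $j$ there is $c_j$ such that
$$\Bigl|\int\phi(pw)\psi(p)\,d\mu_i(p)-\int\phi\,d\mu_i\int\psi\,d\mu_i\Bigr|\le c_j\|w\|^{-1/2}$$
for all $i$, all $w\in H$, and all $G_j$-invariant functions $\phi,\psi$ bounded by $1$.
\item[(b)] $\mu_i(pL_0)\to0$ for every $p\in X$ and every partition subgroup $L\ne G$.
\end{itemize}
Then $\mu$ is $G$-invariant.
\end{prop}
\proof Let $\Sigma$ be the stabilizer of $\mu$, and take $L\subset\Sigma$ from lemma~\ref{group}. Suppose that $L\ne G$. We call a set $pL_0$ a {\em plaque}.

{\em Step 1. Some plaque has positive $\mu$-measure.}

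Condition (a) passes to the limit for functions of compact support, so $\mu$ is $U^+$-ergodic. Call $p$ {\em generic} if, for every locally constant $\phi$ of compact support, the average of $\phi(pu(s))$ over $B_n$ tends to $\int\phi\,d\mu$. These averages form a reverse martingale, so almost every point is generic. If $p$ and $pr$ are generic and $r$ commutes with $U^+$, then $r\in\Sigma$.

Choose a compact set $\Omega$ of generic points with $\mu(X\setminus\Omega)<1/8$. Let $\Omega'$ be the set of $p$ such that, for every $n\ge0$, at least $3/4$ of the $s\in B_n$ satisfy $pu(s)\in\Omega$. Let $\Omega''$ be the set of $p$ such that $pl\in\Omega'$ for more than half of the $l\in L_0$. The $L$-invariance of $\mu$ and Doob's maximal inequality give
$$\mu(X\setminus\Omega'')\le2\mu(X\setminus\Omega')\le8\mu(X\setminus\Omega)<1.$$

Suppose that all plaques are null. Then for each $j\ge1$ there are $p,p'\in\Omega''$ with $p'\in pG_j\setminus pL_0$. Write $p'=pl_0r_0$ with $l_0\in L_j$ and $1\ne r_0\in D_j$. For some $l\in L_0$, both $pl_0l$ and $p'l$ lie in $\Omega'$. Putting $p_j=pl_0l$ and $r_j=l^{-1}r_0l$, we obtain
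$$p_j\in\Omega',\qquad p_jr_j\in\Omega',\qquad 1\ne r_j\in D_j .$$
For every $n$, both $p_ju(s)$ and $p_ju(s)r_j(s)$ lie in $\Omega$ for at least half of the $s\in B_n$. Hence $r_j$ does not commute with $U^+$, because otherwise it would belong to $\Sigma\cap D_1$.

Apply lemma~\ref{poly} with $M=1$ and a fixed $M'$ for which the bound in statement~2 is less than $1/2$. We get $s_j$ such that
$$p_ju(s_j)\in\Omega,\qquad p_ju(s_j)r_j(s_j)\in\Omega,\qquad r_j(s_j)\in D_1\setminus D_{M'} .$$
Passing to a subsequence as $j\to\infty$, we find points $p,\,pr\in\Omega$ with $r\in D_1\setminus D_{M'}$. By statement~3 of the lemma, $r$ commutes with $U^+$. So $1\ne r\in\Sigma\cap D_1$, a contradiction.

{\em Step 2. The orbit of such a plaque is isolated.}

Let $P=p_0L_0$ have measure $\rho>0$. The restriction of $\mu$ to the orbit $p_0L$ is $L$-invariant. So the measure of a plaque $pL_0$ in this orbit is a fixed positive constant divided by the order of the stabilizer of $p$ in $L_0$. For $p\in p_0G_0$ these orders are bounded. Hence only finitely many plaques of $p_0L$ lie in $p_0G_0$.

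The map $r\mapsto p_0rL_0$ on $D_0$ has finite fibres. Therefore only finitely many $r\in D_0$ satisfy $p_0r\in p_0L$. Since $L_0$ normalizes each $D_j$, there is $M\ge1$ such that
\begin{equation}\label{isol}
Pr\cap p_0L=\emptyset\qquad\mbox{for }1\ne r\in D_M .
\end{equation}

{\em Step 3. The measures $\mu_i$ cannot concentrate near $P$.}

Choose $M'>M$ with $2q_y^{-(M'-M-1)/2}<\rho/2$. Let $\phi$ be the characteristic function of the compact open set $PD_{M'}$. For large $i$ we have $\int\phi\,d\mu_i>3\rho/4$.

By (a), the average of $\phi(pu(s))$ over $B_n$ has $\mu_i$-variance at most a constant times $q_y^{-n/2}$, uniformly in $i$. The same is true for $U^-$. We apply Chebyshev's inequality and sum over $n$. This gives $n_0$ such that, for all large $i$ and all $p$ outside a set of $\mu_i$-measure $\rho/4$, both averages exceed $\rho/2$ for all $n\ge n_0$.

Put $j=M+2n_0$. Then $\lim\mu_i(PD_j)\ge\rho$, whereas $\mu_i(P)\to0$ by (b). So for large $i$ some point $p$ outside the exceptional set has the form $p=p_1r$, with $p_1\in P$ and $1\ne r\in D_j$. The element $r$ is not central, so it fails to commute with $U^+$ or with $U^-$, say with $U^+$.

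Take $n\ge n_0$ from lemma~\ref{poly}. Suppose that $s\in B_n$ and $pu(s)\in PD_{M'}$. Then $p_1u(s)r(s)=p_2r'$ with $p_2\in P$ and $r'\in D_{M'}$. Thus $p_2r'r(s)^{-1}\in p_0L$, and (\ref{isol}) gives $r(s)=r'\in D_{M'}$. This happens for a proportion of $s$ less than $\rho/2$, which contradicts the choice of $p$. Hence $L=G$.
\fin

\section{Bundles on the surface}\label{s5}

\subsection{Families and elementary transformations}\label{elem}

For a bundle $E$ on $S$ put $e(E)=\frac12(4c_2(E)-c_1(E)^2)$. This number does not change when $E$ is twisted by a line bundle.

\begin{defin}
A {\em family} is a bundle $E$ on $S$ with $\det E\simeq\Lambda\boxtimes\cO(a)$ for some $a$, taken up to isomorphism and up to twisting by line bundles from $\PP^1$.
\end{defin}

For a family we have $e(E)=2c_2(E)-ad\equiv a\pmod2$. Since $d$ is odd, $N$ is a fine moduli space. So the points $f\in N(K)$ correspond bijectively to the families for which all $E_v$ are stable.

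Let $\mathrm{pr}\colon S\to\PP^1$ be the projection. The bundle $f^*T_N$ is the kernel of the surjective trace map $R^1\mathrm{pr}_*\mathcal End\,E\to R^1\mathrm{pr}_*\cO_S$. The Grothendieck--Riemann--Roch theorem then gives
$$\deg f^*\omega_N^{-1}=c_2(\mathcal End\,E)=2e(E).$$

Let $\Phi$ be a closed fibre of either projection of $S$. Let $A\subset E|_\Phi$ be a line subbundle with quotient $A'$, and put $E'=\ker(E\to A')$. The normal bundle of $\Phi$ is trivial, so $E'|_\Phi$ has a subbundle $A'$ with quotient $A$. Applying the same operation to $(E',A')$ gives $(E,A)$ twisted by $\cO(-\Phi)$. With degrees taken over $k$, we have $c_1(E')=c_1(E)-\Phi$ and $c_2(E')=c_2(E)-\deg_kA$. Therefore
\begin{equation}\label{drop}
e(E')=e(E)-(\deg_kA-\deg_kA').
\end{equation}

\subsection{The mass of balanced bundles}

A bundle $E$ on $S$ is {\em balanced} if its restriction to $\PP^1_F$ is trivial. Let $\mathcal B_n$ be the set of balanced bundles with determinant $\pi^*\Lambda$ and $c_2=n$. They are families with $e=2n$.

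Let $E$ be balanced and put $W=\pi_*E$. Suppose that $E$ restricts to $\cO(j)\oplus\cO(-j)$ on the fibre over $x$, with $j\ge1$. We call $j$ the type at $x$. Replace $E$ by $\ker(E\to\cO(-j))$. The new bundle still contains $\pi^*W$ and has type at most $j$ at $x$. By~(\ref{drop}), its second Chern class is smaller by $j\deg x$.

The determinant decreases at each step, so repetition ends at $\pi^*W$. At each $x$ we obtain a sequence $j_1\ge\dots\ge j_l\ge1$. Its sum is called the {\em charge} of $E$ at $x$. The sum of the charges, weighted by $\deg x$, is $c_2(E)$.

\begin{prop}\label{pmass}
The mass of $\mathcal B_n$ is $(\mathsf B+o(1))q^{4n}$, where
$$\mathsf B=q^{3g-3}\zeta_C(2)\,\frac{hq^{1-g}}{q-1}.$$
As $n\to\infty$, the charges at any finite set of places become independent with respect to the normalized mass. The limiting probabilities of charge $0$ and of charge $1$ at $x$ are
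$$1-q_x^{-1}\qquad\mbox{and}\qquad(1-q_x^{-1})(q_x^{-1}-q_x^{-3}).$$
\end{prop}
\proof We reverse the above procedure. To pass from type $j'\ge0$ to type $j\ge\max(j',1)$, we choose a subbundle $\cO(-j)\subset\cO(j')\oplus\cO(-j')$. This is a pair of coprime binary forms over $k_x$ of degrees $j+j'$ and $j-j'$, up to a scalar. There are $q_x^{2j+1}(1-q_x^{-2})$ choices if $j'<j$, and $q_x^{2j+1}$ choices if $j'=j$. So the generating function of all choices at $x$, counted by charge, is
$$\Psi_x(z)=\prod_{j\ge1}\Bigl(1+(1-q_x^{-2})\frac{q_x^{2j+1}z^j}{1-q_x^{2j+1}z^j}\Bigr)=\prod_{j\ge1}\frac{1-q_x^{2j-1}z^j}{1-q_x^{2j+1}z^j}.$$

The bundle $W$ and the choices are canonically determined by $E$. The sequences $(j_1,\dots,j_l)$ determine $\det W$, and the mass~(\ref{mass}) does not depend on the determinant. Hence
$$\sum_n\mathrm{mass}(\mathcal B_n)z^n=q^{3g-3}\zeta_C(2)\prod_x\Psi_x(z^{\deg x})
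=q^{3g-3}\zeta_C(2)\prod_{j\ge1}\frac{Z_C(q^{2j+1}z^j)}{Z_C(q^{2j-1}z^j)}.$$
In the disc $|z|<q^{-3}$ the only singularity is the simple pole of $Z_C(q^3z)$ at $z=q^{-4}$. At this point the product of the other factors telescopes to $1$. This proves the first statement.

To prescribe the charge at $x$, we replace $\Psi_x$ by one of its terms. The function $\Psi_x(z^{\deg x})$ has no zeros or poles in the same disc. We have $\Psi_x(z)=1+(q_x^3-q_x)z+\cdots$ and $\Psi_x(q_x^{-4})=(1-q_x^{-1})^{-1}$. This proves the other statements.
\fin

\subsection{Adelic orbits}

We fix a non-empty finite set $T$ of closed points of $\PP^1$. Let $k'$ be its splitting field and put $I=T(k')$. Choose a place $y$ with $k'\subset k_y\subset F_y$ and $q_y\ge8[k':k]$. We realize $\Lambda$ as a sheaf of fractional ideals with $\Lambda_y=\cO_y$.

Consider collections $\delta=(\delta_x)$, where $\delta_x$ is a bundle on $\PP^1_{\cO_x}$ whose generic fibre is identified with $\cO^2$. We require that $\det\delta_x=\Lambda_x\otimes\cO$ under this identification, and that $\delta_x=\cO^2$ for almost all $x$. The group $\SL(\A)$ acts on such collections with compact open stabilizers.

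By formal gluing \cite{BL}, the quotient groupoid by $\SL(F)$ is the groupoid of balanced bundles with an isomorphism $\det E\simeq\pi^*\Lambda$. The charges are constant on $\SL(\A)$-orbits. Put
$$X_0=\SL(F)\backslash\SL(\A),$$
with its invariant probability measure $d\alpha$. The normalized mass on $\mathcal B_n$ is then a convex combination, over the orbits, of the images of $d\alpha$ under the maps $\alpha\mapsto\alpha\delta$.

An adelic lattice $\lambda\subset(\A\otimes k')^2$ defines a bundle $V(\lambda)$ on $C_{k'}$. For $\tau\in I$, restriction of $\delta$ to $\tau$ gives such a lattice $\delta_\tau$. The bundle $V(\alpha\delta_\tau)$ is the fibre at $\tau$ of the bundle defined by $\alpha\delta$.

Put $k_T=\prod_{v\in T}k_v$ and $\lambda_0=\prod_x(\cO_x\oplus\Lambda_x)\otimes k_T$. The stabilizer of $\lambda_0$ in $\SL(\A\otimes k_T)$ is $G_0\times\mathcal K$, where $\mathcal K$ is the part away from $y$. Here we identify $\SL(F_y\otimes k_T)$ with the group $G=\SL(F_y)^I$ of section~\ref{s4}. By strong approximation, the space
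$$X=\SL(F\otimes k_T)\backslash\SL(\A\otimes k_T)/\mathcal K$$
has the form $\Gamma\backslash G$. The map $X\to\prod_{v\in T}\Bun_v$ has compact open fibres. It takes the $G$-invariant probability measure to $P_T=\prod_{v\in T}P_v$.

Consider an orbit of charge $0$ at $y$. Choose its representative $\delta$ with $\delta_y=\cO^2$, and write $\delta|_T=\beta\lambda_0$ with $\beta\in\SL(\A\otimes k_T)$ and $\beta_y=1$. Let $\mu_\delta$ be the image of $d\alpha$ under
$$X_0\longrightarrow X,\qquad\alpha\longmapsto\alpha\beta .$$
This map commutes with $H=\SL(F_y)$, so $\mu_\delta$ is $H$-invariant. Its image in $\prod\Bun_v$ is the distribution of $(E_v)_{v\in T}$ on the orbit.

\begin{lemma}\label{tight}
Let $\lambda\subset(\A\otimes k')^2$ be a lattice with $\lambda_y=(\cO_y\otimes k')^2$. Then
$$\int_{X_0}2^{\,\nu(V(\alpha\lambda))/(2\deg y)}\,d\alpha\le16 .$$
\end{lemma}
\proof Denote the integrand by $\varphi(\alpha)$. Let $\mathcal A$ be the operator which averages a function over the points $\alpha\kappa\,\mathrm{diag}(\varpi,\varpi^{-1})$, $\kappa\in\SL(\cO_y)$.

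There are $[k':k]$ places above $y$, of total degree $\deg y$ over $k'$. Such a step preserves the determinant of the bundle, and changes $\nu$ of the subbundle with any given generic fibre by at most $2\deg y$. It lowers this number by exactly $2\deg y$, unless the second column of $\kappa$ lies modulo $\varpi$ on one of $[k':k]$ given lines. The exception has probability at most $1/8$.

If $\nu(V(\alpha\lambda))>2\deg y$, the destabilizing subbundle remains destabilizing after the step. So in this case $\mathcal A\varphi(\alpha)\le(\frac12+\frac28)\varphi(\alpha)$. Otherwise $\mathcal A\varphi(\alpha)\le4$. Hence $\mathcal A^m\varphi\le(3/4)^m\varphi+16$ for all $m$. For any constant $R$, invariance of the measure gives
$$\int\min(\varphi,R)\,d\alpha\le\int\min(\mathcal A^m\varphi,R)\,d\alpha .$$
Let $m\to\infty$, and then $R\to\infty$.
\fin

\begin{lemma}\label{coll}
Let $\delta^{(i)}$ be a sequence of collections as above, such that $\delta^{(i)}$ has charge $1$ at a place $x_i$ and $\deg x_i\to\infty$. Then $\mu_{\delta^{(i)}}(pL_0)\to0$ for every $p\in X$ and every partition subgroup $L\ne G$.
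\end{lemma}
\proof We omit the index $i$. Choose distinct $\tau,\tau'\in I$ in one block of the partition. Let $W_x=H^0(\delta_x)\subset F_x^2$, and let $J$ be its stabilizer in $\SL(F_x)$.

Since the charge is $1$, the bundle $\delta_x$ is obtained from $W_x\otimes\cO$ by a single step, along a subbundle $\cO(-1)$ of the special fibre. Such a subbundle is an isomorphism from $\PP^1_{k_x}$ to the projective line of $W_x\otimes k_x$. So, at each place above $x$, the lattices $\delta_\tau$ and $\delta_{\tau'}$ enlarge the lattice generated by $W_x$ by length one in two different directions. In particular,
\begin{equation}\label{inter}
\delta_{\tau,x}\cap\delta_{\tau',x}=W_x\otimes k' .
\end{equation}
Also, the $J$-orbit of $\delta_{\tau,x}$ has at least $q_x$ elements, because this is true of every $\SL(k_x)$-orbit in $\PP^1(\bar k)$.

Let $\lambda$ be the lattice equal to $W_x\otimes k'$ at $x$ and to $\delta_\tau$ elsewhere. Fix $\alpha\in\SL(\A)$. Suppose that $\kappa,\kappa'\in J$, and that $\alpha\kappa\beta$ and $\alpha\kappa'\beta$ both map to $pL_0$. Then
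$$\gamma\alpha\kappa\beta\in\alpha\kappa'\beta L_0\mathcal K\qquad\mbox{for some }\gamma\in\SL(F\otimes k_T).$$
The component at $y$ shows that $\gamma\in L$. The field $F\otimes k'$ embeds in $F_y$, so the values of $\gamma$ at $\tau$ and $\tau'$ are the same element $\gamma_0\in\SL(F\otimes k')$. Applying the relation to $\lambda_0$, we get
$$\gamma_0\alpha\kappa\delta_\tau=\alpha\kappa'\delta_\tau,\qquad\gamma_0\alpha\kappa\delta_{\tau'}=\alpha\kappa'\delta_{\tau'} .$$
By~(\ref{inter}), $\gamma_0$ is an automorphism of $V(\alpha\lambda)$. So for fixed $\kappa$ there are at most $\sharp\Aut V(\alpha\lambda)$ possibilities for $\kappa'\delta_{\tau,x}$. Averaging over $J$ and then over $\alpha$, we obtain
$$\mu_\delta(pL_0)\le\int_{X_0}\min\bigl(1,\ \sharp\Aut V(\alpha\lambda)/q_x\bigr)\,d\alpha .$$
For bundles $V$ on $C_{k'}$, an upper bound for $\nu(V)$ gives an upper bound for $\sharp\Aut V$. By lemma~\ref{tight} the integral tends to zero as $q_x\to\infty$, uniformly in $\lambda$.
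\fin

\subsection{Equidistribution of restrictions}

\begin{Th}\label{t1}
For every finite set $T$ and every subset $\W\subset\prod_{v\in T}\Bun_v$, the bundles $E\in\mathcal B_n$ with $(E_v)_{v\in T}\in\W$ have mass
$$(\mathsf B\,P_T(\W)+o(1))\,q^{4n}.$$
\end{Th}
\proof Take a sequence $\delta^{(i)}$ as in lemma~\ref{coll}. Only finitely many $V\in\Bun_v$ have $\nu(V)$ below a given bound. So lemma~\ref{tight}, applied to the lattices $\delta^{(i)}_\tau$, shows that the measures $\mu_{\delta^{(i)}}$ form a tight family.

The representation of $\SL(F_y)$ on the orthogonal complement of the constants in $L^2(X_0)$ is tempered. This is a consequence of Drinfeld's theorem, the Ramanujan conjecture for $\mathrm{GL}_2$ over function fields \cite{Dr}. By \cite{CHH}, the matrix coefficients of unit vectors fixed by $H\cap G_j$ are then bounded by $c_j\|w\|^{-1/2}$. Pulling functions back from $X$ to $X_0$, we obtain condition (a) of proposition~\ref{rigid}. Condition (b) is lemma~\ref{coll}.

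Thus every limit point of $\mu_{\delta^{(i)}}$ is the $G$-invariant probability measure. The set $\prod\Bun_v$ is countable, so the images of $\mu_{\delta^{(i)}}$ converge to $P_T$ in total variation.

It follows that for each $\varepsilon>0$ there is $m$ with the following property. On any orbit with charge $0$ at $y$ and charge $1$ at some place of degree at least $m$, the probability of $\W$ differs from $P_T(\W)$ by at most $\varepsilon$. The series $\sum_{\deg x\ge m}q_x^{-1}$ diverges. So by proposition~\ref{pmass} the remaining orbits carry a proportion at most $q_y^{-1}+o(1)$ of the mass of $\mathcal B_n$. Both $\varepsilon$ and $q_y^{-1}$ can be taken arbitrarily small.
\fin

\section{Rational points}\label{s6}

\subsection{General families}

Let $\mathcal P$ be the set of line bundles $A$ on $C$, defined over $k$, with $2\deg A\ge d+1-g$. We put
$$Y=\{V\in N:\ \Hom(A,V)\ne0\ \mbox{ for some }A\in\mathcal P\}.$$
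Only the finitely many $A\in\mathcal P$ with $2\deg A<d$ contribute, so $Y$ is closed. By~(\ref{siegel}),
\begin{equation}\label{rare}
P_v\bigl(\Hom(A,V)\ne0\mbox{ for some }A\in\mathcal P\bigr)\le\sum_{A\in\mathcal P}\frac{q_v^{\,d-2\deg A+2-2g}}{q_v-1}=O(q_v^{-g}).
\end{equation}
Since $p_v\to1$, this shows that $Y\ne N$.

\begin{defin}
A family $E$ is {\em general} if $\Hom(A_K,E_K)=0$ for all $A\in\mathcal P$. We denote by $\mathcal G_e$ the set of general families with $e(E)=e$. For $\W\subset\prod_{v\in T}\Bun_v$, we denote by $\mathcal G_e(\W)$ its subset where $(E_v)_{v\in T}\in\W$.
\end{defin}

Every line bundle on $C_K$ comes from $C$, because $\Pic(S)=\Pic(C)\oplus\mathbb Z$. So for a general family $E_K$ is stable. Hence $\Aut E=k^*$, and $E$ has mass $1$. The general families all of whose fibres are stable are exactly the $K$-points of $N\setminus Y$.

\begin{prop}\label{even}
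We have $\sharp\mathcal G_e=O(q^{2e})$, and $\mathcal G_e$ is empty for $e<0$. As $e\to\infty$ through even values,
\begin{equation}\label{local}
\sharp\mathcal G_e(\W)=(\mathsf B\,P_T(\W)+o(1))\,q^{2e}.
\end{equation}
\end{prop}
\proof After a twist, a family $E$ restricts to $\cO(b)\oplus\cO$ on $\PP^1_F$, where $b\ge0$ and $b\equiv e\pmod2$. If $b=0$, then $E\in\mathcal B_{e/2}$. If $b\ge1$, the saturation of $\cO(b)$ gives an exact sequence
$$0\to A\boxtimes\cO(b)\to E\to\pi^*A'\otimes\mathcal I_Z\to0 .$$
Here $A'=\Lambda A^{-1}$ and $Z$ is a finite subscheme of $S$, of length $z$ over $k$. Put $s=\deg A'-\deg A$. Then $e=2z+bs$. If $E$ is general, then $s\ge g$.

The space of extensions has dimension at most
$$h^1\bigl(S,AA'^{-1}\boxtimes\cO(b)\bigr)+z=(b+1)(s+g-1)+z .$$
There are $h$ choices of $A$ for given $s$. By G\"ottsche's formula \cite{Go}, the numbers of subschemes $Z$ have the generating function $\prod_{j\ge1}Z_S(q^{j-1}u^j)$, where $Z_S$ is the zeta function of $S$. So there are $O(q^{2z})$ choices of $Z$. The number of general families with given $e,b,s$ is therefore
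$$\ll q^{3z+(b+1)(s+g-1)}=q^{2g-2}\cdot q^{\,2e-z-(b-1)(s-g+1)} .$$

For $b=1$ the sum over $z$ is $O(q^{2e})$. For $b\ge2$ we have
$$z+(b-1)(s-g+1)\ge z+\frac{bs}{2g}\ge\frac e{2g},$$
and there are at most $e^2$ pairs $(b,s)$. So the general families with $b\ge2$ number $o(q^{2e})$. Together with proposition~\ref{pmass}, this proves the first statement.

In view of theorem~\ref{t1}, formula~(\ref{local}) follows once we know that the non-general bundles in $\mathcal B_n$ have mass $o(q^{4n})$. By semicontinuity, every fibre $E_v$ of such a bundle belongs to the event in~(\ref{rare}). Apply theorem~\ref{t1} with $T=\{v\}$, and then let $\deg v\to\infty$.
\fin

\subsection{Unstable fibres}

An elementary transformation along $C_v$ does not change $E_K$ or the other closed fibres. By section~\ref{elem} it is an involution on pairs consisting of a general family $E$ and a line subbundle of $E_v$. A subbundle with $\nu>0$ is unique. So~(\ref{drop}) gives, for odd $n\ge1$ and $v\notin T$,
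\begin{equation}\label{bij}
\sharp\{E\in\mathcal G_{e+n\deg v}(\W):\ \nu(E_v)=n\}=\sum_{E'\in\mathcal G_e(\W)}s_n(E'_v).
\end{equation}
The set $T$ may be empty here.

\begin{prop}\label{tail}
Let $q_v>4g^2$, and put $a_e(n)=q^{-2e}\,\sharp\{E\in\mathcal G_e:\nu(E_v)=n\}$. Uniformly in $e$, $v$ and $n$,
$$a_e(1)=O(q_v^{-2}),\qquad a_e(n)=O(q_v^{1-n})\quad(n\ge3).$$
In particular, $O(q^{2e}q_v^{-2})$ families in $\mathcal G_e$ are unstable at $v$.
\end{prop}
\proof Let $\sharp\mathcal G_e\le c_0q^{2e}$ for all $e$. Formula~(\ref{bij}) and statement~1 of lemma~\ref{sub} give $a_e(n)\le2c_0q_v^{1-n}$. For $n=1$, statements 2 and 3 of that lemma give
$$a_e(1)\le2gc_0q_v^{-2}+q_v^{-1}a_{e-\deg v}(1).$$
The numbers $a_e(1)$ are bounded by $c_0$. Taking the supremum over $e$, we find $a_e(1)\le4gc_0q_v^{-2}$.
\fin

\subsection{Families of odd degree}

\begin{prop}\label{odd}
Formula~(\ref{local}) also holds as $e\to\infty$ through odd values.
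\end{prop}
\proof Choose $v\notin T$ of large odd degree. Put $Q=q_v$ and $n=8g+1$. Then $e+n\deg v$ is even, so proposition~\ref{even} applies to the left side of~(\ref{bij}), with the set $T\cup\{v\}$. By~(\ref{hn}), for fixed $v$ and $e\to\infty$ the left side is
$$q^{2e}Q^{n+1-g}\bigl(\mathsf B\,P_T(\W)+O(Q^{-1/2})+o(1)\bigr).$$

On the right side, the families with $\nu(E'_v)\ge2g+3$ number $O(q^{2e}Q^{-2g-2})$ by proposition~\ref{tail}. Each of them contributes at most $2Q^{n+1}$. By lemma~\ref{many}, every other family contributes $Q^{n+1-g}(1+O(Q^{-1/2}))$. Hence the right side is
$$Q^{n+1-g}\bigl(\sharp\mathcal G_e(\W)+O(q^{2e}Q^{-1/2})\bigr).$$
Comparison gives
$$\limsup_{e\to\infty,\ e\ \mathrm{odd}}\bigl|q^{-2e}\,\sharp\mathcal G_e(\W)-\mathsf B\,P_T(\W)\bigr|=O(Q^{-1/2}),$$
and $Q$ is arbitrarily large.
\fin

\subsection{The asymptotic formula}

\begin{Th}\label{t2}
Let $q$ be any prime power and $C$ any curve of genus $g\ge2$ over $\F_q$. Let $U\subset N_K$ be a non-empty open subset disjoint from $Y_K$. Let $T$ be a finite set of closed points of $\PP^1$, possibly empty, and choose $z_v\in N(k_v)$ for $v\in T$. As $e\to\infty$, the number of $f\in U(K)$ with $\deg f^*\omega_N^{-1}=2e$ and $f(v)=z_v$ for all $v\in T$ is
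$$\frac{(c+o(1))\,q^{2e}}{\prod_{v\in T}\sharp N(k_v)},$$
where $c>0$ is given by~(\ref{const}).
\end{Th}
\proof First let $U=(N\setminus Y)_K$. We must count the $E\in\mathcal G_e$ with $E_v\simeq z_v$ for $v\in T$ and with all fibres stable.

Take $m$ large, and impose stability only at the points of degree at most $m$. Each stable bundle has $P_v$-measure $p_v/\sharp N(k_v)$. By propositions~\ref{even} and~\ref{odd}, the number of such families is
$$\frac{\bigl(\mathsf B\prod_{\deg v\le m}p_v+o(1)\bigr)q^{2e}}{\prod_{v\in T}\sharp N(k_v)} .$$
By proposition~\ref{tail}, the conditions at the other points remove
$$O\Bigl(q^{2e}\sum_{\deg v>m}q_v^{-2}\Bigr)=O(q^{2e-m})$$
families. Letting $m\to\infty$, we get the required formula with the constant $\mathsf B\prod_vp_v$. This constant is positive by proposition~\ref{p1}.

We now evaluate it. For $\mathrm{Re}\,s>1$,
$$\prod_v(1-q_v^{-s})\,\zeta_{C_v}(s+1)=\frac{\zeta_S(s+1)}{\zeta_{\PP^1}(s)}=\zeta_C(s+1)\,\frac{\zeta_C(s)}{\zeta_{\PP^1}(s)} .$$
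By the Weil bounds, the product on the left converges absolutely for $\mathrm{Re}\,s>1/2$. At $s=1$ the right side is $\zeta_C(2)hq^{-g}$. Therefore
$$\mathsf B\prod_vp_v=\frac{\mathsf B}{\zeta_C(2)hq^{-g}}\prod_v(1-q_v^{-1})\frac{\sharp N(k_v)}{q_v^{3g-3}}=c .$$

Finally, let $Y'\subset N_K$ be any proper closed subset. Its closure in $N\times\PP^1$ has $O_{Y'}(q_v^{3g-4})$ rational points in the fibre over $v$. These points form a set of $P_v$-measure $O_{Y'}(q_v^{-1})$. Apply~(\ref{local}) with $T=\{v\}$ and let $\deg v\to\infty$. We see that only $o(q^{2e})$ of the points counted above lie in $Y'$. This proves the theorem for every $U$.
\fin

\begin{nt}{\em
Formula~(\ref{main}) is false for $U=N_K$. Let $\deg A=(d-1)/2$. The non-split extensions of $\Lambda A^{-1}$ by $A$ are stable, and they define a morphism $\PP^{g-1}\to Y$. By lemma~\ref{sub} it is finite. A rational curve of degree $e$ in $\PP^{g-1}$ has anticanonical degree $2e$ in $N$. So $Y$ has $\gg q^{ge}$ points of height $q^{2e}$.

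For $g=2$ and $q$ odd, $Y$ is a finite union of lines in the intersection of two quadrics $N\subset\PP^5$. In this case theorem~\ref{t2} counts the morphisms $\PP^1\to N$ of degree $e$ whose images are not among these lines.}
\end{nt}

\begin{nt}{\em
The proof of proposition~\ref{rigid} uses compactness, so we obtain no rate of convergence in theorem~\ref{t2}.}
\end{nt}

\end{document}
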